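# One Brownian motion suffices: exponential mixing for the weakly damped stochastic KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the damped KdV equation on the real line, driven by any nonzero, spatially smooth, white-in-time noise, has a unique invariant measure and is exponentially mixing. The damping may be arbitrarily small, and the noise may be a single Brownian motion times a compactly supported function. If the noise contains two explicit profiles, the same holds in the presence of an arbitrary smooth deterministic force. We prove the corresponding results on the torus, where exponential mixing for arbitrary damping was open even for nondegenerate white noise.

## 1. Introduction

Let $X=\mathbb R$ or $X=\mathbb T=\mathbb R/2\pi\mathbb Z$. Functions are real valued, primes denote spatial derivatives, and $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(X)$. Let $H^\infty=\bigcap_kH^k(X)$, with its Fréchet topology. We study
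$$
du+(u_{xxx}+uu_x+\lambda u)\,dt=f\,dt+d\zeta,\qquad \zeta(t)=\sum_{i\ge1}\phi_iW_i(t). \tag{1.1}
$$
Here $\lambda>0$, $f\in H^\infty$, the $W_i$ are independent Brownian motions, and $\sum_i\|\phi_i\|_{H^k}^2<\infty$ for every $k$. Put $\Phi h=\sum_i h_i\phi_i$ for $h\in\ell^2$. Let $P_t$ be the Markov semigroup of (1.1) on $H^\infty$.

### Previous results

On the line, Ekren, Kukavica and Ziane [EKZ] proved the Feller property in $H^1$ and the existence of an invariant measure. We know of no earlier uniqueness theorem on the line.

On the torus, Glatt-Holtz, Martinez and Richards [GMR] proved uniqueness when the first $N$ Fourier modes are forced, with $N$ large in terms of $\lambda,f,\Phi$. They proved exponential mixing for large $\lambda$. Chen, Xiang, Zhang and Zhao [CXZZ] proved exponential mixing on the torus for a *bounded* localized noise with sufficiently many modes and $f=0$. They state that exponential mixing for white-in-time noise and arbitrary damping remains open.

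For other weakly damped equations with white noise, Liu and Lu [LL] obtained a spectral gap for the cubic wave equation with saturating noise. For the cubic Schrödinger equation, polynomial mixing is known on $\mathbb T^3$ with saturating noise [LLS], and on $\mathbb R$ with sufficiently many forced modes [NP].

### New results

Our only nondegeneracy assumption is:

**(N)** *No nontrivial translation of $X$ fixes all the $\phi_i$.*

On the line, (N) just says that $\Phi\neq0$.

To describe the admissible forces, let $\mathcal E$ be the smallest linear subspace of $H^\infty$ that contains $\operatorname{Ran}\Phi$ and satisfies
$$
a_1,\dots,a_n,\ b,\ (a_1^2+\dots+a_n^2)'\in\mathcal E\quad\Longrightarrow\quad (a_1b)'\in\mathcal E. \tag{1.2}
$$

**Theorem 1.** *Let $\lambda>0$ and assume (N). There is $\varepsilon_0=\varepsilon_0(\lambda,\Phi)>0$ such that the following holds whenever $\operatorname{dist}_{L^2}(f,\mathcal E)<\varepsilon_0$, and in particular when $f=0$. Equation (1.1) has a unique invariant probability measure $\mu$ on $H^\infty$, and there are $C,c>0$ such that*
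$$
\Big|P_t\varphi(v)-\int\varphi\,d\mu\Big|\le Ce^{-ct}(1+\|v\|) \tag{1.3}
$$
*for all $t\ge0$, all $v\in H^\infty$, and all $1$-Lipschitz functions $\varphi:L^2\to[-1,1]$.*

**Corollary 2.** *For every $\lambda>0$, the conclusion of Theorem 1 holds in each of the following cases.*

1. *$X=\mathbb R$, $\Phi\ne0$ is arbitrary, and $f$ is zero or small in $L^2$.*
2. *$X=\mathbb R$, $f$ is arbitrary, and $\operatorname{Ran}\Phi$ either contains $\operatorname{sech}x$ and $(\operatorname{sech}^2x)'$ or is dense in $L^2$.*
3. *$X=\mathbb T$, some $\phi_i$ has minimal period $2\pi$, and $f$ is zero or small in $L^2$.*
4. *$X=\mathbb T$, $f$ is arbitrary with mean zero, and $\operatorname{Ran}\Phi$ contains $\sin x$ and $\cos x$.*

**Corollary 3.** *Assume the hypotheses of Theorem 1.*

1. *Suppose that the dynamics on smooth data extends to a Feller semigroup on $H^s$, $s\ge0$, or on the mean-zero subspace of $H^s(\mathbb T)$. Then $\mu$ is its only invariant probability measure, and (1.3) holds for all data in that space. This applies to the semigroups of [EKZ] on $H^1(\mathbb R)$ and of [GMR].*
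2. *For $v\in H^\infty$ and $\varphi$ bounded and Lipschitz on $H^k$, the left side of (1.3) is $O(e^{-ct/(k+1)})$.*

We assume more smoothness of $f$ and $\Phi$ than [EKZ] and [GMR] do, and our constants are not explicit. We do not treat forces far from $\mathcal E$. The condition on $f$ is used only in Section 4.

### Method

The main new step is a Hörmander-type theorem for an *arbitrary* noise profile (Section 3). An elementary identity and polynomial approximation reduce it to finitely many copies of KdV driven by a common control. The scaling symmetry of Burgers' equation then separates the copies, and unique continuation finishes the argument. The exponential rate uses an exponential moment of $\int\|u_x\|_\infty dt$, a quantity that is exactly critical for the KdV scaling.

The general strategy is to compensate a compact part of the linearized flow by shifting the noise. It comes from [HM06, KNS, N, CXZ] and, in the form closest to ours, from [LL]. We also use modified conservation laws as in [GMR], the energy equation method as in [R], propagation arguments as in [LRZ], saturation as in [AS, GHM], pathwise roughness as in [FS], and the proof of Harris' theorem in [HM11].

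## 2. A priori estimates

### 2.1. Conservation laws

For $k\ge1$, KdV has a conserved quantity $I_k(u)=\|u^{(k)}\|^2+Q_k(u)$ [MGK]. Here $Q_k$ is a linear combination of integrals $\int\prod_{i=1}^du^{(n_i)}$ with $d\ge3$, $n_i<k$ and $2d+\sum n_i=2k+4$.

Put $m_k=2+4k/3$ and $\langle u\rangle=(1+\|u\|^2)^{1/2}$. By Sobolev embedding and interpolation,
$$
\|u^{(n_i)}\|_{L^d}\le C\|u\|_{H^k}^{\theta_i}\|u\|^{1-\theta_i},\qquad \theta_i=\frac{n_i+1/2-1/d}{k}.
$$
The sum $\theta=\sum\theta_i=2-\frac{3(d-2)}{2k}$ satisfies $\theta<2$ and $\frac\theta2+\frac{d-\theta}{m_k}=1$. Hence each integral in $Q_k$ is bounded by $\varepsilon\|u\|_{H^k}^2+C_\varepsilon\langle u\rangle^{m_k}$.

For $A_k$ large, the conserved quantity $V_k=I_k+A_k\langle u\rangle^{m_k}\ge1$ therefore satisfies
$$
V_k\asymp\|u\|_{H^k}^2+\langle u\rangle^{m_k},\qquad DV_k(u)u\ge\tfrac32V_k-C, \tag{2.1}
$$
$$
|D^jV_k(u)(h,\dots,h)|\le C\|h\|_{H^k}^jV_k^{1-j/m_k},\qquad j=1,2. \tag{2.2}
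$$
For (2.2), note that the $i$-th factor above is at most $CV_k^{\theta_i/2+(1-\theta_i)/m_k}$. These exponents sum to $1$, and each is at least $1/m_k$.

### 2.2. The flow

Write $F(u)=f-u'''-uu'-\lambda u$ and $\Omega_T=\{\zeta\in C([0,T];H^\infty):\zeta(0)=0\}$. For every $(v,\zeta)\in H^\infty\times\Omega_T$, the equation
$$u(t)=v+\int_0^tF(u)\,ds+\zeta(t)$$
has a unique solution $u(t)=S_t(v,\zeta)$ in $C([0,T];H^\infty)$, and it depends continuously on $(v,\zeta)$.

This is the classical energy method [BS] applied to $\tilde u=u-\zeta$, whose equation is damped KdV with the extra term $(\zeta\tilde u)_x$ and a smooth source. With constants depending on $\zeta$, integration by parts gives
$$\tfrac d{dt}V_2(\tilde u)\le CV_2(\tilde u),\qquad \tfrac d{dt}\|\tilde u\|_{H^k}^2\le C_k(1+\|\tilde u_x\|_\infty)(1+\|\tilde u\|_{H^k}^2).$$
So solutions are global. Continuity follows from the $L^2$ estimate for differences and interpolation. The same method shows that the linear equations used below, whose variable coefficients lie in $C([0,T];H^\infty)$, are well posed in every $H^s$, forward and backward in time.

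Suppose $U$ solves the equation with the same path $\zeta$ and an additional force $r$. Then $w=u-U$ solves $w_t+w_{xxx}+(Uw)_x+ww_x+\lambda w=-r$, so
$$
\|w(t)\|\le\Lambda_t(U)\Big(e^{-\lambda t}\|w(0)\|+\int_0^t\|r\|\,ds\Big),\qquad \Lambda_t(U)=\exp\Big(\frac12\int_0^t\|U_x\|_\infty ds\Big). \tag{2.3}
$$
Only the regularity of $U$ enters this bound.

We also use Kato's identity. If $Y_t+Y_{xxx}=R$ and $b\in C_c^\infty((0,T)\times X)$, then
$$
3\iint b_xY_x^2=\iint(b_t+b_{xxx})Y^2+2\iint bYR. \tag{2.4}
$$
By mollification, it holds for $Y\in L^2_tH^1_x$ and $R\in L^2_tH^{-1}_x$.

### 2.3. Lyapunov functions

Let $u$ solve (1.1) with $u(0)=u_0$. Itô's formula gives a constant $B\ge1$ such that
$$
\mathbb E\|u(t)\|^2\le e^{-\lambda t}\|u_0\|^2+B^2. \tag{2.5}
$$

**Lemma 4.** *Given $\bar u\in H^\infty$, there is $V:H^\infty\to[1,\infty]$ with compact sublevel sets such that $V(\bar u)<\infty$ and*
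$$
\mathbb EV(u(t))\le e^{-\lambda t/2}V(u_0)+3. \tag{2.6}
$$
*There are also a Borel function $G\ge1$, finite exactly where $V$ is, and constants $C_*,T_0,\delta_0>0$ such that, for $T\ge T_0$ and $0\le\delta\le\delta_0$,*
$$
\big(\mathbb E\,\Lambda_T(u)^{2\delta}G(u(T))^2\big)^{1/2}\le C_*e^{C_*\delta T}\Big(e^{-\lambda T/2}+\frac3{V(u_0)}\Big)^{1/8}G(u_0). \tag{2.7}
$$

*Proof.* Let $\mathcal L$ be the generator. By (2.1) and (2.2),
$$
\mathcal LV_k=DV_k(u)(f-\lambda u)+\tfrac12\sum_iD^2V_k(u)(\phi_i,\phi_i)\le-\lambda V_k+C_k.
$$

On $\mathbb T$ let $\rho=1$. On $\mathbb R$ choose a smooth $\rho\ge1$ that tends to infinity as $|x|\to\infty$, has $\rho',\rho'',\rho'''$ bounded, and satisfies $\int\rho(f^2+\bar u^2+\sum\phi_i^2)<\infty$. For $\rho_n=n\tanh(\rho/n)$ we have, uniformly in $n$,
$$
\mathcal L\!\int\!\rho_nu^2=\int\Big(\rho_n'''u^2-3\rho_n'u_x^2+\tfrac23\rho_n'u^3+\rho_n\big(2fu-2\lambda u^2+\textstyle\sum\phi_i^2\big)\Big)\le-\lambda\!\int\!\rho_nu^2+CV_1.
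$$
Put $V_0=\int\rho u^2+AV_1$ with $A$ large. Stopping, Fatou's lemma and the limit $n\to\infty$ give
$$
\mathbb EV_k(u(t))\le e^{-\lambda t/2}V_k(u_0)+C_k,\qquad k\ge0. \tag{2.8}
$$
We may take $C_k\ge V_k(\bar u)$. Then $V=1+\sum_{k\ge0}2^{-k}V_k/C_k$ satisfies (2.6) and is finite at $\bar u$. Its sublevel sets are closed, bounded in each $H^k$, and have uniformly small $L^2$ tails. Hence they are compact.

Let $E=V_2^{3/7}$. Since $m_2=14/3$,
$$
\|u_x\|_\infty\le C\|u\|_{H^2}^{3/4}\|u\|^{1/4}\le CV_2^{3/8+3/56}=CE.
$$
By Itô's formula, concavity and (2.2), $dE\le(-aE+C)dt+dN$. Here $a=3\lambda/7$, and $N$ is a local martingale with
$$d\langle N\rangle\le CV_2^{-8/7}V_2^{2-3/7}dt=CE\,dt.$$
Put $\eta=a/C$. For a $C^1$ function $\kappa:[0,T]\to[0,\eta]$, the exponential supermartingale of $\int\kappa\,dN$ gives
$$
\mathbb E\exp\Big(\kappa(T)E(u(T))+\int_0^T\big(\tfrac a2\kappa-\dot\kappa\big)E\,dt\Big)\le\exp\Big(\kappa(0)E(u_0)+C\int_0^T\kappa\,dt\Big).
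$$
Take first $\kappa$ to be a constant multiple of $\delta$, and then $\kappa=\eta e^{a(t-T)/2}$. For small $\delta$ and large $T$ we obtain
$$
\mathbb E\Lambda_T(u)^{4\delta}\le e^{\eta E(u_0)/4+C\delta T},\qquad \mathbb Ee^{\eta E(u(T))}\le Ce^{\eta E(u_0)/2}.
$$
Set $G=(Ve^{\eta E})^{1/8}$. These bounds, (2.6), and Hölder's inequality with exponents $2,4,4$ give (2.7). ∎

## 3. Hypoellipticity for an arbitrary profile

### 3.1. The algebra generated by one function

By (N), some $\phi_i$ is nonconstant. Call it $\phi$. Let $\mathcal A$ be the smallest linear space that contains $\phi$ and is closed under $(a,b)\mapsto(ab)'$. Let $\mathcal A^2=\operatorname{span}\{ab:a,b\in\mathcal A\}$, so that derivatives of elements of $\mathcal A^2$ lie in $\mathcal A$. Closures of these spaces are taken in $H^\infty$.

**Lemma 5.** *There are an open interval $I$ and affine maps $\tau_j(y)=\alpha_jy+d_j$, $1\le j\le m$, with $\tau_1=\mathrm{id}$, which map $I$ bijectively onto disjoint intervals of $X$ and have the following property. For $g\in C_c^\infty(I)$, define $g^\sharp(\tau_jy)=\alpha_j^2g(y)$, and $g^\sharp=0$ outside these intervals. Then $g^\sharp\in\overline{\mathcal A^2}$.*

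*Proof.* The identity
$$
2a'bc=b(ac)'+c(ab)'-a(bc)'
$$
shows that $\mathcal A^2$ is stable under multiplication by $a'$ for each $a\in\mathcal A$. Taking $a=\phi$ and $a=(\phi^2)'$, we see that it is stable under multiplication by $\phi'$ and by $\phi\phi''$. Polynomials are dense in $C^\infty(\mathbb R^2)$, so
$$
\phi^2\,\Gamma(\phi',\phi\phi'')\in\overline{\mathcal A^2}\qquad\text{for all }\Gamma\in C^\infty(\mathbb R^2). \tag{3.1}
$$

The function $\phi'$ is nonconstant, and on $\mathbb R$ it tends to zero at infinity. By Sard's theorem it attains a nonzero regular value. For a small interval $J$ around this value, $(\phi')^{-1}(J)$ is a finite disjoint union of intervals $x_j(J)$, where the $x_j$ are smooth inverse branches of $\phi'$.

Put $s_j=(\phi\phi'')\circ x_j$. After passing to a subinterval of $J$, we may assume that no $\phi\circ x_j$ vanishes. We may also assume that, for each $j$, either $s_j\equiv s_1$ or the sets $s_j(J)$ and $s_1(J)$ have disjoint closures. Number the branches of the first kind $1,\dots,m$. For $r\in J$,
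$$
\frac{dx_j}{dr}=\frac{\phi(x_j)}{s_j},\qquad \frac d{dr}\log|\phi(x_j)|=\frac r{s_j}.
$$
For $j\le m$, the second equation gives $\phi(x_j)=\alpha_j\phi(x_1)$ with a constant $\alpha_j\ne0$. The first then gives $x_j=\alpha_jx_1+d_j$.

Let $I=x_1(J)$. Choose a smooth $\chi$ equal to $1$ on $s_1(J)$ and to $0$ on $s_j(J)$ for $j>m$. Apply (3.1) to $\Gamma(r,s)=\chi(s)\,(g/\phi^2)(x_1(r))$, extended by zero for $r\notin J$. The resulting function is $g^\sharp$. ∎

Only the translations among the $\tau_j$ can obstruct hypoellipticity. Define
$$
\mathcal O=\Big\{v\in L^2:\ \prod_{j\ge2,\ \alpha_j=1}\big(v(y+d_j)-v(y)\big)\ \text{is not a.e. zero on }I\Big\},
$$
where an empty product is $1$. This set is open in $L^2$, because an $L^2$-convergent sequence has an a.e. convergent subsequence.

### 3.2. Unique continuation

We use the following theorem of Saut and Scheurer [SS].

> Let $w\in L^2_{\rm loc}(t_1,t_2;H^3_{\rm loc}(\mathbb R))$ solve $w_t+w_{xxx}+r_1w_x+r_0w=0$, with $r_0,r_1$ bounded. If $w$ vanishes on $(t_1,t_2)\times I_0$ for a nonempty open interval $I_0$, then $w$ vanishes on $(t_1,t_2)\times\mathbb R$.

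It applies on $\mathbb T$ by periodic extension. We need it for $L^2$ solutions of the adjoint linearized equation
$$
p_t+p_{xxx}+up_x-\lambda p=0,\qquad u\in C([0,T];H^\infty). \tag{3.2}
$$
The derivative $q=p_x$ solves
$$
q_t=-q_{xxx}-(uq)_x+\lambda q. \tag{3.3}
$$

**Lemma 6.** *If $p\in C([0,T];L^2)$ solves (3.2) and $p_x=0$ on a nonempty open box $(t_1,t_2)\times I_0$, then $p_x\equiv0$.*

*Proof.* We first show by induction that $p\in L^2_{\rm loc}(t_1,t_2;H^k_{\rm loc})$ for all $k$. Assume this for some $k\ge0$, and let $Y_\varepsilon$ be a spatial mollification of $\partial_x^kp$. By Friedrichs' commutator lemma, $(\partial_t+\partial_x^3+u\partial_x)Y_\varepsilon$ is bounded in $L^2_{\rm loc}$.

Given $0\le\chi\in C_c^\infty(X)$, choose $\chi_0\in C_c^\infty(I_0)$ with the same integral, and $g\in C_c^\infty(X)$ with $g'=\chi-\chi_0$. Apply (2.4) with $b=\theta(t)g(x)$, where $0\le\theta\in C_c^\infty(t_1,t_2)$. After integrating the transport term by parts, the right side is bounded as $\varepsilon\to0$. For small $\varepsilon$, $\partial_xY_\varepsilon$ vanishes on the support of $\theta\chi_0$. Hence $\iint\theta\chi(\partial_xY_\varepsilon)^2$ is bounded, which completes the induction.

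The Saut–Scheurer theorem now gives $q=0$ on $(t_1,t_2)\times X$. Uniqueness for (3.3) gives $q\equiv0$. ∎

### 3.3. The Hörmander-type theorem

Fix $T>0$. Let $\Omega_*\subset\Omega_T$ consist of the paths with values in the closed span of the $\phi_i$ that have the following property. For each rational $t\in(0,T)$, the sequence
$$\sqrt n\,\big(\zeta(t+1/n)-\zeta(t)\big)$$
has $0$ and every $\phi_i$ as cluster points in $H^\infty$.

This set has probability one. Indeed, each term has the law of $\zeta(1)$, whose support contains $0$ and the $\phi_i$. So the sequence visits any given neighbourhood of one of these points infinitely often with positive probability. By Blumenthal's zero–one law, it does so almost surely.

**Proposition 7.** *Let $\zeta\in\Omega_*$ and $u_0\in H^\infty$. Suppose that $u(t)=S_t(u_0,\zeta)$ lies in $\mathcal O$ for some $t\in[0,T]$. If $p\in C([0,T];L^2)$ solves (3.2) and $(p(t),\phi)=0$ for all $t$, then $p_x\equiv0$.*

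*Proof.* Put $q=p_x\in C([0,T];H^{-1})\cap C^1([0,T];H^{-4})$.

**Step 1: differentiating identities.** Consider functionals $\Psi(u,q)=\langle q,P[u]\rangle$, where $P[u]$ is a polynomial in $u$ and finitely many of its derivatives, with coefficients in $H^\infty$. Each $\Psi$ is a continuous polynomial on $H^N\times H^{-4}$ for some $N$.

For $a\in H^\infty$, let $D_a$ denote differentiation in the direction $(a,0)$. Let $Z$ denote differentiation along the vector field
$$\big(F(u),\,-q'''-(uq)'+\lambda q\big).$$
Both operators preserve this class of functionals. Let $\mathcal N$ be the set of $\Psi$ in the class that vanish at $(u(t),q(t))$ for all $t$.

Let $\Psi\in\mathcal N$, let $t\in(0,T)$ be rational, and put $\Delta=\zeta(t+h)-\zeta(t)$. Taylor's formula at $(u(t),q(t))$ gives
$$
0=D_\Delta\Psi+hZ\Psi+O(\|\Delta\|_{H^N}^2)+o(h).
$$
Divide by $\sqrt h$ along a sequence on which $\Delta/\sqrt h\to\phi_i$. This gives $D_{\phi_i}\Psi=0$ for every $i$, and hence $D_\Delta\Psi=0$. Now divide by $h$ along a sequence on which $\Delta/\sqrt h\to0$. This gives $Z\Psi=0$. By continuity in $t$, the operators $D_{\phi_i}$ and $Z$ preserve $\mathcal N$.

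Since $[D_a,[D_b,Z]]=-D_{(ab)'}$, the operator $D_a$ preserves $\mathcal N$ for every $a\in\mathcal A$. By continuity, the same holds for $a\in\overline{\mathcal A}$.

Suppose that $a\in\mathcal A$ and $(p,a)\equiv0$. Differentiating in time gives $\langle q,a''+ua\rangle\equiv0$. Applying $D_b$ with $b\in\mathcal A$ gives $\langle q,ab\rangle\equiv0$, that is, $(p,(ab)')\equiv0$. Starting from $a=\phi$, we conclude that $p(t)$ annihilates $\mathcal A$, and that
$$
q(t)\text{ annihilates }\overline{\mathcal A^2}\text{ for all }t. \tag{3.4}
$$

**Step 2: finitely many copies of KdV.** On $I$, define
$$
u_j=\alpha_j^{-1}u\circ\tau_j,\qquad f_j=\alpha_j^{-1}f\circ\tau_j,\qquad q_j=|\alpha_j|^3q\circ\tau_j,\qquad c_j=\alpha_j^{-3}.
$$
In these variables,
$$
Zu_j=-c_ju_j'''-u_ju_j'-\lambda u_j+f_j,\qquad Zq_j=-c_jq_j'''-(u_jq_j)'+\lambda q_j. \tag{3.5}
$$

Consider formal polynomials $R$ in the variables $u_j^{(k)},q_j^{(k)}$ that are linear in the $q$ variables and have coefficients in $C^\infty(I)$. Call $R$ a *relation* if, evaluated on our solution, it vanishes in $\mathcal D'(I)$ for all $t$. By (3.4) and Lemma 5, $\sum_jq_j$ is a relation.

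The operator $Z$ acts on these polynomials as the derivation given by (3.5). For $a\in C^\infty(I)$, let $\tilde D_a$ be the derivation with $\tilde D_au_j=a$ and $\tilde D_aq_j=0$ for all $j$. Both derivations annihilate the coefficients and commute with the total derivative $\partial$ in $y$.

Both also preserve relations. Indeed, if $R$ is a relation and $\psi\in C_c^\infty(I)$, then $\langle R,\psi\rangle\in\mathcal N$, and so $\langle ZR,\psi\rangle\in\mathcal N$. Next choose $g\in C_c^\infty(I)$ with $g'=a$ near the support of $\psi$. Adding $(g^\sharp)'\in\overline{\mathcal A}$ to $u$ adds $g'$ to every $u_j$. Therefore $\langle\tilde D_aR,\psi\rangle=D_{(g^\sharp)'}\langle R,\psi\rangle\in\mathcal N$.

This has two consequences.

**(a)** *Each operator $\Delta_k=\sum_j\partial/\partial u_j^{(k)}$ preserves relations.* We have $\tilde D_a=\sum_ka^{(k)}\Delta_k$, and relations may be multiplied by smooth functions. Take $a=1,y,y^2,\dots$ in turn.

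**(b)** *Give $u_j^{(k)}$ and $q_j^{(k)}$ weight $k+1$, and give the coefficients weight $0$. Then each homogeneous component of a relation is a relation.* For affine $a$, the derivation $K_a=[Z,\tilde D_a]-\lambda\tilde D_a$ preserves relations and satisfies
$$
K_au_j^{(k)}=(au_j)^{(k+1)},\qquad K_aq_j^{(k)}=(aq_j)^{(k+1)}.
$$
Hence $K_y-yK_1$ multiplies each monomial by its weight. Polynomials in this operator isolate the homogeneous components.

**Step 3: separating the copies.** We claim that
$$R_{k,l}=\sum_jc_j^lu_j^kq_j$$
is a relation for all $k,l\ge0$. We know this for $R_{0,0}$. By (3.5),
$$
-ZR_{k,l}=\sum_jc_j^{l+1}\big(ku_j^{k-1}u_j'''q_j+u_j^kq_j'''\big)+\partial R_{k+1,l}+(k-1)\lambda R_{k,l}-k\sum_jc_j^lf_ju_j^{k-1}q_j. \tag{3.6}
$$
The four terms have weights $k+4$, $k+3$, $k+1$ and $k$.

Suppose that $R_{k,l}$ is a relation. By (b), so is $\partial R_{k+1,l}$. Applying $-Z$ again and taking the component of weight $k+5$, we find that $\partial^2R_{k+2,l}$ is a relation. By (a), so is
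$$\Delta_2\partial^2R_{k+2,l}=(k+2)R_{k+1,l}.$$
Thus we can raise $k$. We can also raise $l$, because (3.6) gives $-\Delta_3ZR_{1,l}=R_{0,l+1}$. The claim follows.

For fixed $t$, consider the following polynomial in $(c,s)$, whose coefficients are smooth in $y$:
$$
\Pi(c,s)=\prod_{i\ge2}\big((c-c_i)^2+(s-u_i(t,y))^2\big).
$$
The claim gives $0=\sum_j\Pi(c_j,u_j)q_j=\Pi(c_1,u_1)q_1$.

Now $c_i=c_1$ exactly when $\alpha_i=1$, and in that case $u_i(t,y)=u(t,y+d_i)$. Since the trajectory meets $\mathcal O$, the continuous function $\Pi(c_1,u_1)$ is positive on an open space-time box. Hence $q=0$ on that box, and Lemma 6 finishes the proof. ∎

## 4. Reachability

For $g_0,g_1\in H^\infty$, say that *$g_0\to g_1$ in time $t$ with constants $(A,\varepsilon)$* if, with positive probability,
$$
\|S_t(v,\zeta)-g_1\|\le A\|v-g_0\|+\varepsilon\qquad\text{simultaneously for all }v\in H^\infty.
$$
By independence of increments, such moves can be concatenated. The times add, and the constants become $(A_1A_2,\,A_2\varepsilon_1+\varepsilon_2)$.

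**Lemma 8.** *Let $U\in C^1([0,t];H^\infty)$ satisfy $\dot U=F(U)+a+r$ with a fixed $a\in\mathcal E$. Then $U(0)\to U(t)$ in time $t$ with any constants*
$$A>e^{-\lambda t}\Lambda_t(U),\qquad \varepsilon>\Lambda_t(U)\int_0^t\|r\|\,ds.$$

*Proof.* **Step 1: $a\in\operatorname{Ran}\Phi$.** The path $s\mapsto sa$ lies in the support of the law of $\zeta$. For $\zeta$ close to this path, apply (2.3) with the reference trajectory $U(s)+\zeta(s)-sa$.

**Step 2: fast jumps.** Write $g_0\rightsquigarrow g_1$ if, for every $\varepsilon>0$, we have $g_0\to g_1$ in some time less than $\varepsilon$ with constants $(1+\varepsilon,\varepsilon)$. This relation is transitive, and it is closed under $L^2$ limits of $g_1$ within $H^\infty$. Consider the linear space
$$
\mathcal C=\{a\in H^\infty:\ g\rightsquigarrow g+\sigma a\text{ for all }g\in H^\infty,\ \sigma\in\mathbb R\}.
$$
Step 1 with $U(s)=g+\sigma sa/t$ and $t\to0$ shows that $\operatorname{Ran}\Phi\subset\mathcal C$.

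If $a\in\mathcal C$, then $g\rightsquigarrow g-(a^2)'$. To see this, take
$$U(s)=g+(2/t)^{1/2}a-(s/t)(a^2)',\qquad 0\le s\le t.$$
Both $\|\dot U-F(U)\|$ and $\|U_x\|_\infty$ are $O(t^{-1/2})$. Jump from $g$ to $U(0)$, follow $U$ using Step 1, and jump by $-(2/t)^{1/2}a$. Then let $t\to0$.

Now suppose that $a_1,\dots,a_n,b$ and $(\sum a_j^2)'$ lie in $\mathcal C$. For any $M>0$ and $\sigma\in\mathbb R$, we can jump by
$$
M^2\Big(\sum_ja_j^2\Big)'-\Big(\big(Ma_1-\tfrac{\sigma b}{2M}\big)^2\Big)'-\sum_{j\ge2}\big((Ma_j)^2\big)'=\sigma(a_1b)'+O(M^{-2}).
$$
So $\mathcal C$ has property (1.2), and therefore $\mathcal E\subset\mathcal C$.

**Step 3: $a\in\mathcal E$.** Take $t'<t$ and split $[0,t']$ into $n$ equal intervals $[t_k,t_{k+1}]$. On each interval, $U_k(s)=U(s)-(s-t_k)a$ solves $\dot U_k=F(U_k)+r+O(1/n)$. Follow $U_k$ using Step 1, and then jump to $U(t_{k+1})$ using Step 2.

Choose the jumps to have total duration less than $t-t'$. Spend the remaining time following the constant path $U(t')$. Taking $t'$ close to $t$, then $n$ large, and then the jump errors small gives the stated constants. ∎

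**Proposition 9.** *There is $\varepsilon_0(\lambda,\Phi)>0$ such that, if $\operatorname{dist}_{L^2}(f,\mathcal E)<\varepsilon_0$, the following hold.*

1. *There is $\bar u\in H^\infty$ such that, for all $M,\varepsilon>0$ and all sufficiently large $t$,*
$$\inf_{\|v\|\le M}\mathbb P\big(\|S_t(v,\zeta)-\bar u\|\le\varepsilon\big)>0.$$
2. *For every $M>0$,*
$$\lim_{T\to\infty}\ \sup_{\|v\|\le M}\mathbb P\big(S_t(v,\zeta)\notin\mathcal O\text{ for all }t\le T\big)=0.$$

*Proof.* Write $f=f_0+f_1$ with $f_0\in\mathcal E$ and $\|f_1\|<\varepsilon_0$. For small $\varepsilon_0$, the contraction principle in $H^3$ solves
$$\bar u=(\partial_x^3+\lambda)^{-1}(f_1-\bar u\bar u'),$$
with $\|\bar u\|_{H^3}\le C_\lambda\varepsilon_0$ and $\|\bar u'\|_\infty\le\lambda$. Bootstrapping gives $\bar u\in H^\infty$. Since $F(\bar u)=f_0$, Lemma 8 gives $\bar u\to\bar u$ in any time $t>0$ with constants $(2e^{-\lambda t/2},\varepsilon/2)$. This proves part 1.

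A real vector space is not a finite union of proper subspaces. So by (N) there is $a\in\operatorname{Ran}\Phi$ that is fixed by none of the translations $\tau_j$ with $j\ge2$, $\alpha_j=1$. Let $U$ solve the unforced damped KdV equation with $U(0)=a$.

We claim that $U(t_0)\in\mathcal O$ for some $t_0\in(0,1)$. Otherwise $(0,1)\times I$ is covered by the zero sets of the finitely many continuous functions $w_j=U(t,y+d_j)-U(t,y)$, with $j\ge2$ and $\alpha_j=1$. One of them then vanishes on an open box. It solves
$$\partial_tw_j+w_j'''+(bw_j)'+\lambda w_j=0,\qquad b=\tfrac12\big(U+U(\cdot+d_j)\big).$$
By the Saut–Scheurer theorem and backward uniqueness, $w_j(0)=0$. This contradicts the choice of $a$.

So $\mathcal O$ contains an $L^2$ ball of some radius $r_0$ about $U(t_0)$. None of $a,U,t_0,r_0$ depends on $f$.

Starting from $\|v\|\le M$, approach $\bar u$ as in part 1, jump to $\bar u+a$, and then follow $U$. The last move is allowed by Lemma 8, since $\dot U=F(U)-f_0-f_1$. We end within $2\Lambda_{t_0}(U)(C_\lambda+1)\varepsilon_0$ of $U(t_0)$. Choose $\varepsilon_0$ so that this is less than $r_0$. Thus for every $M$ there are $t_M,p_M>0$ with
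$$
\mathbb P\big(S_{t_M}(v,\zeta)\in\mathcal O\big)\ge p_M\qquad\text{for }\|v\|\le M.
$$

Given $M$ and $\varepsilon$, use (2.5) to choose $M'$ such that $\mathbb P(\|S_t(v,\zeta)\|>M')\le\varepsilon$ for all $t$ and all $\|v\|\le M$. Let $\pi_n$ be the probability of being outside $\mathcal O$ at all times $kt_{M'}$, $k\le n$. The Markov property gives $\pi_{n+1}\le\pi_n-p_{M'}(\pi_n-\varepsilon)$. Hence $\pi_n\le(1-p_{M'})^n+\varepsilon$, which proves part 2. ∎

## 5. Local stabilization

The next lemma says that weakly null perturbations feel only the damping.

**Lemma 10.** *Let $u_n\to u$ in $C([0,T];H^\infty)$, $g_n\to g$ in $L^2_tL^2_x$, and $\varepsilon_n\to0$. Let $z_n\in C([0,T];H^\infty)$ solve*
$$
\partial_tz_n+z_n'''+(u_nz_n)'+\varepsilon_nz_nz_n'+\lambda z_n=g_n,
$$
*with $\|z_n(0)\|\le1$ and $z_n(0)\rightharpoonup z_0$ in $L^2$. Let $z$ solve*
$$
z_t+z'''+(uz)'+\lambda z=g,\qquad z(0)=z_0. \tag{5.1}
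$$
*Then $\limsup_n\|z_n(T)-z(T)\|\le e^{-\lambda T}$.*

*Proof.* We have the energy identity
$$
e^{2\lambda t}\|z_n(t)\|^2=\|z_n(0)\|^2+\int_0^te^{2\lambda s}\Big(2(g_n,z_n)-\int u_n'z_n^2\,dx\Big)ds. \tag{5.2}
$$
By approximation, $z$ satisfies the analogous identity.

By (5.2), $z_n$ is bounded in $L^\infty_tL^2_x$, so $\partial_tz_n$ is bounded in $L^2_tH^{-3}_x$. Every weak limit solves (5.1), whose solution is unique by duality with (3.2). Thus $y_n=z_n-z$ satisfies $y_n(t)\rightharpoonup0$ for every $t$.

Put $Y_n=(1+\partial_x)^{-1}y_n$, which is bounded in $L^\infty_tH^1_x$. Since $L^1\subset H^{-3/4}$, the sequence $(\partial_t+\partial_x^3)Y_n$ is bounded in $L^2_tH^{-3/4}_x$. By Rellich's theorem and dominated convergence, $Y_n\to0$ in $L^2_tH^{3/4}_{\rm loc}$.

Consequently (2.4) gives $\iint b_x(Y_n')^2\to0$ for every test function $b$. Since $y_n=Y_n+Y_n'$, also $\iint b_xy_n^2\to0$. Approximating $e^{2\lambda t}u$ by test functions in $L^1_tH^2_x$, we obtain $\iint e^{2\lambda t}u'y_n^2\to0$.

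So the integral term in (5.2) converges to its counterpart for $z$. Subtracting the two identities and using weak convergence, we get
$$
e^{2\lambda T}\|y_n(T)\|^2=\|z_n(0)\|^2-\|z_0\|^2+o(1)\le1+o(1).\qquad∎
$$

Let $\mathcal H=L^2(0,T;\ell^2)$. For $h\in\mathcal H$, put $\hat h(t)=\int_0^t\Phi h(s)\,ds$.

**Proposition 11.** *Let $\zeta_0\in\Omega_*$, and suppose that $S_t(u_0,\zeta_0)\in\mathcal O$ for some $t\le T$. Then there are a bounded linear map $L:L^2\to\mathcal H$, a number $r>0$, and a neighbourhood of $(u_0,\zeta_0)$ in $H^\infty\times\Omega_T$ such that*
$$
\|S_T(v+w,\zeta+\widehat{Lw})-S_T(v,\zeta)\|\le6e^{-\lambda T}\|w\| \tag{5.3}
$$
*for all $(v,\zeta)$ in this neighbourhood and all $w\in H^\infty$ with $\|w\|\le r$.*

*Proof.* Let $u(t)=S_t(u_0,\zeta_0)$. For $g=\Phi h$, write the solution of (5.1) at time $T$ as $z(T)=Jz_0+\mathcal Mh$. If $p$ solves (3.2), then
$$(p(T),\mathcal Mh)=\int_0^T(p,\Phi h)\,dt.$$
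By Proposition 7, every function orthogonal to $\operatorname{Ran}\mathcal M$ is constant.

Let $\pi$ be the orthogonal projection onto the constants, so $\pi=0$ on $\mathbb R$. Then the closure of $\operatorname{Ran}\mathcal M$ contains $\ker\pi$. Also $\pi J=e^{-\lambda T}\pi$.

Let $\Pi_N$ be the projection onto the first $N$ vectors of an orthonormal basis of $L^2$. Lemma 10, with $u_n=u$, $g_n=0$ and $\varepsilon_n=0$, gives $\|J(1-\Pi_N)\|\le2e^{-\lambda T}$ for large $N$. Fix such an $N$. Since $\Pi_N$ has finite rank, there is a finite-rank $L$ with $\|(1-\pi)J\Pi_N+\mathcal ML\|\le e^{-\lambda T}$. Then
$$
\|J+\mathcal ML\|\le4e^{-\lambda T}.
$$

Suppose that (5.3) fails along a sequence $(v_n,\zeta_n)\to(u_0,\zeta_0)$ with $\varepsilon_n=\|w_n\|\to0$. Put
$$u_n(t)=S_t(v_n,\zeta_n),\qquad z_n(t)=\varepsilon_n^{-1}\big(S_t(v_n+w_n,\zeta_n+\widehat{Lw_n})-u_n(t)\big).$$
Along a subsequence, $z_n(0)\rightharpoonup z_0$. The forces $g_n=\Phi Lz_n(0)$ converge strongly, because $L$ has finite rank. Lemma 10 gives
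$$\limsup\|z_n(T)\|\le\|(J+\mathcal ML)z_0\|+e^{-\lambda T}\le5e^{-\lambda T},$$
a contradiction. ∎

## 6. Proof of Theorem 1

Take $\bar u$ from Proposition 9, and $V,G$ from Lemma 4. Choose constants in the following order.

* Choose $\sigma>0$ with $2C_*e^{-\lambda\sigma/2}\le\frac14$, and put $C_\sigma=C_*e^{C_*\sigma}$.
* Choose $\varepsilon\in(0,1)$ with $2C_\sigma\sqrt\varepsilon\le\frac14$.
* Choose $M\ge6$ with $C_\sigma(4/M)^{1/8}\le\frac12$, and put $K=\{V\le M\}$.
* Choose $T\ge T_0$ so large that $\delta:=\sigma/T\le\min(\delta_0,1)$ and $e^{-\lambda T/2}\le1/M$. Require also that every solution starting in $K$ meets $\mathcal O$ by time $T$ with probability greater than $1-\varepsilon$. This is possible by Proposition 9.

For bounded Borel $\varphi:H^\infty\to\mathbb R$ and $0<\beta\le1$, define
$$
[\varphi]=\sup_{\substack{V(u)<\infty\\ v\in H^\infty,\ v\ne u}}\frac{|\varphi(u)-\varphi(v)|}{G(u)\|u-v\|^\delta},\qquad |\varphi|_\beta=\sup_{u,v\in H^\infty}\frac{|\varphi(u)-\varphi(v)|}{1+\beta\|u\|^\delta+\beta\|v\|^\delta}.
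$$
By (2.5),
$$
\mathbb E\|S_t(v,\zeta)\|^\delta\le e^{-\lambda\delta t/2}\|v\|^\delta+B,\qquad |P_t\varphi|_1\le(1+2B)|\varphi|_1. \tag{6.1}
$$

### Step 1: a Doeblin–Fortet inequality

We show that
$$
[P_T\varphi]\le\tfrac12[\varphi]+C|\varphi|_1. \tag{6.2}
$$

First we make Proposition 11 uniform on $K$. Fix $u_0\in K$. By inner regularity, there is a compact set of paths, of probability greater than $1-\varepsilon$, on which the hypotheses of Proposition 11 hold. The neighbourhoods in that proposition can be taken to be products whose second factor is a ball for a norm of $C([0,T];H^N)$.

Cover the compact set by finitely many of the concentric balls of half the radius. Take Lipschitz cutoffs $0\le\psi_i\le1$, equal to $1$ on these half-balls and to $0$ outside the full balls. Put
$$\chi_i=\psi_i\prod_{j<i}(1-\psi_j)\quad(i\ge1),\qquad \chi_0=1-\sum_{i\ge1}\chi_i.$$
Then $\mathbb E\chi_0(\zeta)\le\varepsilon$. For $i\ge1$, estimate (5.3) holds with an operator $L_i$ whenever $\chi_i(\zeta)>0$, the initial state is near $u_0$, and $\|w\|$ is small. Since $K$ is compact, finitely many such families $(\chi_i,L_i)$ and a single radius $r>0$ serve all initial states in $K$.

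Now let $V(u)<\infty$ and $v=u+w\in H^\infty$. We may assume $\varphi(0)=0$.

*Case $u\notin K$.* Use the same noise for both solutions. By (2.3) and (2.7),
$$|P_T\varphi(v)-P_T\varphi(u)|\le\tfrac12[\varphi]G(u)\|w\|^\delta.$$

*Case $u\in K$ and $\|w\|>r$.* By (6.1), the difference is at most $C|\varphi|_1\|w\|^\delta$.

*Case $u\in K$ and $\|w\|\le r$.* Put $h_0=0$ and $h_i=L_iw$, and let $\Xi(\zeta)=\varphi(S_T(v,\zeta))$. Then
$$
P_T\varphi(v)-P_T\varphi(u)=\sum_{i\ge0}\mathbb E\,\chi_i(\zeta)\big[\Xi(\zeta+\hat h_i)-\varphi(S_T(u,\zeta))\big]+\sum_{i\ge1}\mathbb E\,\chi_i(\zeta)\big[\Xi(\zeta)-\Xi(\zeta+\hat h_i)\big].
$$

Consider the first sum, and note that $6e^{-\lambda T}\le e^{-\lambda T/2}$. By (5.3), and by (2.7) with exponent $0$, the terms with $i\ge1$ contribute at most
$$
[\varphi]e^{-\lambda\sigma/2}\|w\|^\delta\,\mathbb EG(S_T(u,\zeta))\le\tfrac14[\varphi]G(u)\|w\|^\delta.
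$$
By (2.3), Cauchy–Schwarz and (2.7), the term $i=0$ contributes at most
$$2C_\sigma\sqrt\varepsilon\,[\varphi]G(u)\|w\|^\delta\le\tfrac14[\varphi]G(u)\|w\|^\delta.$$

For the second sum, the Cameron–Martin formula gives
$$
\mathbb E\,\chi_i(\zeta)\Xi(\zeta+\hat h_i)=\mathbb E\,\chi_i(\zeta-\hat h_i)\Xi(\zeta)\varrho_i,\qquad \mathbb E(\varrho_i-1)^2=e^{\|h_i\|_{\mathcal H}^2}-1\le C\|w\|^2.
$$
Moreover $|\chi_i(\zeta-\hat h_i)-\chi_i(\zeta)|\le C\|w\|$, and $(\mathbb E\,\Xi^2)^{1/2}\le C|\varphi|_1$ by (2.5). So the second sum is at most $C|\varphi|_1\|w\|\le C'|\varphi|_1\|w\|^\delta$. This proves (6.2).

Iterating (6.2) and using (6.1), we find a constant $C_1$, independent of $n$, such that
$$
[P_{nT}\varphi]\le2^{-n}[\varphi]+C_1|\varphi|_1. \tag{6.3}
$$

### Step 2: contraction

Choose $\varepsilon_1>0$ with $16C_1G(\bar u)\varepsilon_1^\delta\le1$. By Proposition 9, there are $n\ge2$ and $p\in(0,1]$ such that $e^{-\lambda\delta nT/2}\le\frac12$ and
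$$
\mathbb P\big(\|S_{nT}(v,\zeta)-\bar u\|\le\varepsilon_1\big)\ge p\qquad\text{whenever }\|v\|^\delta\le8B.
$$
Put $Q=P_{nT}$, $\beta=p^2/(24B)$, and
$$N(\varphi)=\max\Big\{|\varphi|_\beta,\ \frac{[\varphi]}{4C_1}\Big\}.$$
Suppose $N(\varphi)\le1$. Since $|\varphi|_1\le|\varphi|_\beta$, estimate (6.3) gives $[Q\varphi]/(4C_1)\le\frac12$.

Given $u,v\in H^\infty$, put $s=\|u\|^\delta+\|v\|^\delta$, and run the two solutions independently. If $s\ge8B$, then (6.1) gives
$$
|Q\varphi(u)-Q\varphi(v)|\le1+\beta\big(\tfrac s2+2B\big)\le\frac{1+6\beta B}{1+8\beta B}\,(1+\beta s).
$$
If $s\le8B$, both solutions end within $\varepsilon_1$ of $\bar u$ with probability at least $p^2$. On that event, the two values of $\varphi$ differ by at most $2[\varphi]G(\bar u)\varepsilon_1^\delta\le\frac12$. Hence
$$
|Q\varphi(u)-Q\varphi(v)|\le1-\tfrac12p^2+6\beta B=1-\tfrac14p^2.
$$
Therefore $N(Q\varphi)\le\vartheta N(\varphi)$ for a constant $\vartheta<1$.

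### Step 3: conclusion

For $\varphi$ as in the theorem, $|\varphi(u)-\varphi(v)|\le2\min(1,\|u-v\|^\delta)$, so $N(\varphi)\le C$. Step 2 and (6.1) give $|P_t\varphi|_1\le Ce^{-ct}$ for all $t\ge0$. That is,
$$
|P_t\varphi(u)-P_t\varphi(v)|\le Ce^{-ct}(1+\|u\|^\delta+\|v\|^\delta). \tag{6.4}
$$

The semigroup is Feller on $H^\infty$. By (2.6), the Krylov–Bogoliubov argument started at $\bar u$ gives an invariant measure $\mu$ with $\int V\,d\mu<\infty$. Integrating (6.4) against $\mu(du)$ gives (1.3).

If $\nu$ is any invariant probability measure, dominated convergence gives
$$\int\varphi\,d\nu=\int P_t\varphi\,d\nu\longrightarrow\int\varphi\,d\mu.$$
Bounded $L^2$-Lipschitz functions determine Borel probability measures on $H^\infty$, so $\nu=\mu$. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 2.** Parts 1 and 3, and the dense-range case of part 2, are immediate.

For part 4, we have $(\sin^2x+\cos^2x)'=0$. So by (1.2), $\mathcal E$ contains $(b\sin x)'$ and $(b\cos x)'$ for every $b\in\mathcal E$. By induction it contains all mean-zero trigonometric polynomials.

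For the remaining case of part 2, put $b_0=\operatorname{sech}x$ and $b_{n+1}=(b_0b_n)'$. By (1.2), every $b_n$ lies in $\mathcal E$. We show that their span is dense in $L^2(\mathbb R)$.

Use the variable $y=\sinh x$, so that $\partial_y=b_0\partial_x$ and $dx=b_0\,dy$. Then $b_0b_n=\partial_y^nk$, where $k(y)=(1+y^2)^{-1}$. Suppose that $p\in L^2(dx)$ is orthogonal to every $b_n$, and regard $p$ as a function of $y$. Then
$$
\int|p|\,k\,dy=\int|p|\,b_0\,dx<\infty,\qquad \int p\,\partial_y^nk\,dy=0\quad\text{for all }n\ge0.
$$
Thus the real analytic function $p*k$ vanishes identically. Since $\hat k(\xi)=\pi e^{-|\xi|}$ is smooth and nonzero away from $0$, the tempered distribution $\hat p$ is supported at $0$. So $p$ is a polynomial in $\sinh x$. As $p\in L^2(dx)$, it is zero. ∎

**Proof of Corollary 3.** For part 1, both sides of (1.3) are continuous in $v\in H^s$, so the estimate extends by density. Uniqueness follows as in Step 3 of Section 6.

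For part 2, compose $\varphi$ with the Fourier cutoff to $|\xi|\le R$, where $R\ge1$. The result has $L^2$-Lipschitz constant $O(R^k)$. By (2.8) for $V_{k+1}$ and the bound $\int V\,d\mu<\infty$, the cutoff changes $P_t\varphi(v)$ and $\int\varphi\,d\mu$ by $O(1/R)$, uniformly in $t$. Apply (1.3) with $R=e^{ct/(k+1)}$. ∎
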